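# Yudovich's uniqueness condition for the two-dimensional Euler equations is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yudovich proved uniqueness for the planar Euler equations when $\|\omega_0\|_{L^p}\le\theta(p)$ and $\int^\infty dp/(p\theta(p))=\infty$. Kelliher proved a quantitative inviscid limit under the same hypothesis. We show that, for every nondecreasing $\theta$, this condition is necessary for both conclusions. In particular, uniqueness fails, without any force, for a vorticity that is smooth outside one point and bounded by $(\log\log(1/|z|))^{1+\delta}$. For bounded vorticity, we show that the exponent in Chemin's inviscid-limit rate must decay exponentially in time.

## 1. Introduction

We study the unforced Euler equations on $\mathbb R^2$,
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega ,$$
for compactly supported vorticity of mean zero. We write $u^\nu$ for the Navier–Stokes velocity with viscosity $\nu$ and the same datum.

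### Known results

Yudovich proved uniqueness for bounded vorticity [Y1]. He later extended it to an admissible class of growth bounds $\|\omega_0\|_p\le\theta(p)$ [Y2], which contains every $\theta$ with
$$\int_2^\infty\frac{dp}{p\,\theta(p)}=\infty. \tag{Y}$$
Thus $\theta(p)=\log p$ is allowed. Kelliher [K] proved uniqueness in the plane for admissible $\theta$, together with a rate for $u^\nu\to u$ in $L^2$. For bounded vorticity this is Chemin's rate $\nu^{\frac12e^{-CT}}$ [Che], which Seis [S] refined by a logarithm.

Vishik [V] proved nonuniqueness for $L^p$ vorticity with a force. Unforced nonuniqueness was obtained in 2026 by Choi [Cho], Coiculescu [Co], and Hou, Qin, Song and Zhang [H1, H2]. Choi's data have $\|\omega_0\|_p\asymp p^{4+\delta}$.

The slowest growth known to us is that of [H2], which covers every nondecreasing $\theta$ with $\int^\infty dp/\theta(p)<\infty$, for example $p(\log p)^{1+\delta}$. That paper also shows that its vortex arrays cannot do better. Both [Cho] and [H2] state that they leave the sharpness of (Y) open. The remaining gap runs from $\log p$ to $p\log p$.

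### New results

**Theorem 1.** Let $\theta:[2,\infty)\to(0,\infty)$ be nondecreasing and violate (Y). There is a vorticity $\omega_0$, supported in $\{|z|\le e^{-2}\}$, odd in each variable and smooth away from the origin, with
$$|\omega_0(z)|\le\theta(\log(1/|z|)),\qquad \|\omega_0\|_p\le\theta(p)\quad(2\le p<\infty),$$
from which the unforced Euler equations have a continuum of distinct global solutions. Each satisfies $u\in C([0,\infty);L^2)$ and, for every finite $p$, $\omega\in C([0,\infty);L^p)$ and $\|\omega(t)\|_p=\|\omega_0\|_p$.

Let $\mathcal B_\theta$ be the set of mean-zero vorticities supported in the unit disc with $\|\omega_0\|_p\le\theta(p)$ for all $p\ge2$.

**Corollary 2.** For continuous nondecreasing $\theta$, the following are equivalent.

1. Condition (Y) holds.
2. $\theta$ is admissible in the sense of [Y2, K].
3. Every datum in $\mathcal B_\theta$ has only one finite-energy Euler solution with vorticity in $L^\infty_{\rm loc}([0,\infty);L^p)$ for all finite $p$.
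4. For every $T$, $\sup_{t\le T}\|u^\nu(t)-u(t)\|_2\to0$ as $\nu\to0$, uniformly over smooth data in $\mathcal B_\theta$.

**Theorem 3.** Consider smooth mean-zero vorticities supported in the unit disc with $|\omega_0|\le1$. There are absolute constants $c,T_0>0$ such that the following hold for every $T\ge T_0$.

1. For every sufficiently small $\delta$, two such data satisfy $\|u_0-u_0'\|_2\le\delta$ and $\sup_{t\le T}\|u(t)-u'(t)\|_2\ge\delta^{\,e^{-cT}}$.
2. For every sufficiently small $\nu$, one such datum satisfies $\sup_{t\le T}\|u^\nu(t)-u(t)\|_2\ge\nu^{\,e^{-cT}}$.

So the exponents in Yudovich's stability estimate and in Chemin's rate are optimal up to the constant multiplying $T$. Corollary 2(4) and Theorem 3 concern estimates that are uniform over a class, and the extremal datum may depend on $\nu$. For a fixed smooth datum, separation at times of order $\log(1/\nu)$ is proved in [HHY].

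### The mechanism

The datum consists of *shells* and *wave packets*, indexed by a geometric sequence $L_n$.

Shell $n$ has amplitude about $\theta(L_n)$ and occupies a number of dyadic scales proportional to $L_n$. It produces a strain of order $L_n\theta(L_n)$ near the origin for a time of order $1/\theta(L_n)$. These times are summable exactly when (Y) fails. We arrange that this strain reverses its sign and then reverses back.

A small shear tilts the wavefronts of packet $n$. The strain stretches the wave until its Reynolds stress converts the tilt into a mean flow. The reversed strain amplifies that mean flow, which then shears the larger packet $n-1$. In this way information passes from arbitrarily small scales to a fixed scale in bounded time.

Several ingredients come from earlier work:

- The logarithmically large strain of odd–odd vorticity is due to Bahouri and Chemin [BC]. Lemma 5 below is a variant of the key lemma of Kiselev and Šverák [KS].
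- Amplification by unmixing is Orr's mechanism.
- Reynolds stresses drive the inverse cascade of Coiculescu and Palasek [CP].
- High-order approximation followed by an energy estimate is Grenier's method [G].
- Passing from finite cascades to nonuniqueness by compactness is also the strategy of [Cho, Co, H2].

## 2. Reduction to a finite cascade

Put
$$\gamma=10^{-4},\qquad L_n=(1+\varepsilon)^n,\qquad N_n=e^{L_n},\qquad M=\gamma/\varepsilon .$$
We first choose $\varepsilon$ small, then two large integers $k$ and $r$, and finally a large starting index $n_0$. Constants $C$ and $O(\cdot)$ are independent of these choices. Constants $c$ and those in $\lesssim$ may depend on $\varepsilon,k,r$ and on the number of derivatives taken, but on nothing else.

**Proposition 4.** There is an absolute $\varepsilon>0$ such that the following holds for all sufficiently large $n_0$ and all $J>n_0$. Let $(A_n)_{n_0-1\le n\le J+100}$ be positive and nondecreasing, with
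$$A_n\le n^{3/2},\qquad \sum_n A_n^{-1}\le\varepsilon^2 .$$
Then there is a one-parameter family of smooth odd–odd data
$$\omega_0^\kappa=\sum_{n=n_0-1}^{J+100}\omega_n+\sum_{n=n_0}^J\rho_n$$
with these properties.

(i) The $\omega_n$ have disjoint supports, $|\omega_n|\le CA_n$, and $\sum|\rho_n|\le1$. Both $\omega_n$ and $\rho_n$ are supported in $\{|z|\le e^{-L_n/2}\}$. Their derivatives of each order are bounded independently of $J$ and $\kappa$.

(ii) Only $\rho_J$ depends on $\kappa$, and $\|\rho_J\|_2\le e^{-(M-1)L_J}$.

(iii) There are a time $t_*\le\varepsilon$, a test function $\chi_*$ with $\|\nabla\chi_*\|_2\le1$, and an interval $I$ of length at least $e^{-7ML_{n_0}}$, such that $\int\chi_*\,\omega^\kappa(t_*)$ takes every value in $I$ as $\kappa$ varies. Here $\omega^\kappa$ is the Euler solution. Neither $\chi_*$ nor $I$ depends on $J$.

**Proof of Theorem 1.** Extend $\theta$ by $\theta(2)$ to $[0,2]$. Set $B_n=\theta(L_n/2)/\theta(2)$, so that $\sum B_n^{-1}<\infty$. Define
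$$\frac1{A_n}=n^{-3/2}\sum_{i=1}^n\frac{i^{3/2}-(i-1)^{3/2}}{B_i}.$$
Then $A_n$ is nondecreasing, $A_n/n^{3/2}$ is nonincreasing, and $A_n\le\min(B_n,n^{3/2})$. Exchanging the sums shows that $\sum A_n^{-1}<\infty$. Fix $n_0$ large and apply Proposition 4 for every $J$.

By (i), $|\omega_0^\kappa(z)|\le C\theta(\log(1/|z|))/\theta(2)$. Comparing $A_n$ with its value at the last index for which $L_n\le2p$ gives
$$\theta(2)A_n\lesssim\theta(p)(1+L_n/p)\lesssim\theta(p)e^{L_n/(2p)}.$$
Since $\|\omega_0^\kappa\|_p^p\le\sum_n(CA_n)^pe^{-L_n}$, we obtain $\|\omega_0^\kappa\|_p\lesssim\theta(p)/\theta(2)$.

Pass to a subsequence $J\to\infty$ along which $t_*$ converges and each $\omega_n$ and $\rho_n$ converges in $C^\infty$. By (i) and (ii), the data converge in every finite $L^p$ to a limit $\omega_0$. It is smooth away from $0$ and independent of the choice of $\kappa$.

Given $\beta\in I$, choose $\kappa=\kappa(J)$ so that $\int\chi_*\omega^\kappa(t_*)=\beta$. The vorticities are bounded in every $L^p$, the velocities are uniformly bounded, and the supports grow at most linearly. By the usual compactness argument, a further subsequence of the velocities converges in $C_{\rm loc}([0,\infty);L^2)$ to an Euler solution with datum $\omega_0$. Continuity and conservation of the $L^p$ norms follow from [DL].

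At the limiting time, $\int\chi_*\omega=\beta$. Different values of $\beta$ therefore give different solutions. The scaling $\omega\mapsto b\,\omega(bt,\cdot)$ with small $b$ removes the constants from the bounds. ∎

**Proof of Corollary 2.** The implications (1)⇒(2) and (2)⇒(3),(4) are in [K]. The rate there depends on the datum only through $\theta$ and a bound for the velocities in $L^\infty$, which is uniform on $\mathcal B_\theta$. Theorem 1 gives (3)⇒(1).

If (1) fails, the preceding proof gives pairs of smooth data in $\mathcal B_\theta$ whose velocities are arbitrarily close in $L^2$, while their Euler solutions separate by a fixed amount in bounded time. For fixed $\nu$, the Navier–Stokes solution map is Lipschitz on bounded subsets of $L^2$. Hence (4) fails. ∎

**Proof of Theorem 3.** Take $J=n_0+R$ and $A_n\equiv A=(R+102)/\varepsilon^2$. Divide the vorticities by $CA$ and rescale time. The separation occurs before time $T$ if $R=\lfloor c_1T\rfloor$, with $c_1$ small and $T_0$ large.

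Given $\delta$, take the least $n_0$ with $e^{-ML_J/2}\le\delta$. The data corresponding to the endpoints of $I$ are $\delta$-close. For small $\delta$, their solutions separate by at least
$$e^{-7ML_{n_0}}/(CA)\ge\delta^{15(1+\varepsilon)^{-R}}.$$
This proves (1).

Since velocity and vorticity are bounded, parabolic smoothing gives $\|\nabla\omega^\nu(t)\|_\infty\le C((\nu t)^{-1/2}+\nu^{-1})$. Hence $\int_0^T\|\nabla u^\nu\|_\infty\le C_1T\log(1/\nu)$. Apply (1) with $\delta=\nu^{2C_1T}$. The two Navier–Stokes solutions stay within $\delta^{1/2}$ of each other. So one of them differs from its Euler solution by at least $\frac12(\delta^{e^{-cT}}-\delta^{1/2})$. Decreasing $c$ and increasing $T_0$ gives (2). ∎

The rest of the paper proves Proposition 4.

## 3. The Biot–Savart law in logarithmic coordinates

All vorticities are odd in $x$ and in $y$. We describe them in the quadrant $x,y>0$, where their supports lie in the unit square. Write $z=x+iy$. The velocity of $g$ is $u[g]=(\psi_y,-\psi_x)$, where $\psi=\int G(z,z')g(z')\,dz'$ and
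$$G(z,z')=\frac1{4\pi}\log\Big(1+\frac{16\,xyx'y'}{|z^2-z'^2|^2}\Big).$$

Set $\xi=(\log x,\log y)$ and
$$s=-\tfrac12\log(xy),\qquad v=\tfrac12\log(x/y),\qquad m=s-|v|=-\log\max(x,y).$$
We call $s$ the *level* and $m$ the *depth*. Points with $v<0$ are *incoming*, and points with $v>0$ are *outgoing*.

We write $\partial=(x\partial_x,y\partial_y)$ and define $C^j$ norms using $\partial$. The symbol $\nabla$ and all $L^2$ norms refer to $z$. In the coordinates $\xi$ the velocity is
$$V[g]=(u_1/x,\;u_2/y).$$
Put $\mathbf e=(1,-1)$ and $g^{\rm d}(\sigma)=g(e^{-\sigma},e^{-\sigma})$.

We use four elementary estimates:
$$\|u[g]\|_2+\|V[g]\|_2\le C\|g\|_2, \tag{3.1}$$
$$\|V[g]\|_\infty\le C\|\nabla u[g]\|_\infty\le Ca\log(e+\|\nabla g\|_\infty/a)\quad\text{if }|g|\le a, \tag{3.2}$$
$$|\nabla u[g]|\le C(|V[g]|+|\partial V[g]|+|g|), \tag{3.3}$$
$$|\partial^jV[g](z)|\lesssim\delta^{-2-j}\|u[g]\|_2\quad\text{if }|z|\le2,\ \ \delta\le\min(1,\operatorname{dist}(z,\operatorname{supp}g)). \tag{3.4}$$
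The first uses Hardy's inequality, and the second is the usual logarithmic estimate. For (3.3), when $y\le x$, express $\partial_xu$ through $V$ and recover $\partial_yu$ from the divergence and the curl. Estimate (3.4) follows from harmonicity and the vanishing of the normal velocity on the axes.

**Far field.** Where $|z-z'|\ge\max(|z|,|z'|)/C$, the function $G/(xyx'y')$ is smooth up to the axes, homogeneous of degree $-4$, and even in each variable. There the kernel of $V$, with all its logarithmic derivatives in $z$ and $z'$, is
$$\lesssim x'y'/\max(|z|,|z'|)^4. \tag{3.5}$$

**Lemma 5.** Fix a point with coordinates $s,v,m$. Define
$$\Lambda_m[g]=\frac4\pi\int_{m'<m}\frac{x'y'}{|z'|^4}\,g\,dz'=\frac2\pi\int_{-\infty}^m\!\int_{\mathbb R}\frac{g\;dv'\,dm'}{\cosh^2 2v'},\qquad R[g]=V[g]-\Lambda_m[g]\mathbf e,$$
$$[g]_j=\sup_{\xi'}\;e^{-|m'-m|-2(1-\varepsilon)|v'|}\sum_{i\le j}|\partial^ig(\xi')|.$$
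Let $D=x\partial_x+y\partial_y$. Let $T=y\partial_y$ if $y\le x$, and $T=x\partial_x$ otherwise. At the given point:

(a) $DV[g]=V[Dg]$, $\ |\Lambda_m[Dg]|\lesssim[g]_0$, and $|T^jV[g]|\lesssim[g]_j$ for $j\ge1$.

(b) $|R[g]|\lesssim[g]_1$.

(c) If $|v'|\le v_0$ on $\operatorname{supp}g$, then $|R[g]|\lesssim(1+v_0)\|g\|_\infty$.

(d) If $s'\ge s_0\ge s+5$ on $\operatorname{supp}g$, then $|V[g]|\lesssim e^{s-s_0}\|g\|_\infty$.

*Proof.* The first two claims in (a) follow from scale invariance and integration in $m'$. For the others, normalize $z=(1,y)$ with $y\le1$. Let $f$ be $g$ times a cutoff equal to $1$ on $[\frac12,2]\times[0,2]$ and supported in $[\frac14,3]\times[0,3]$. Let $\phi[f]$ be its Dirichlet potential in the upper half-plane.

Remove from $V[g]$ the field of $\phi[f]$ and the constant $\Lambda_0[g]\mathbf e$. By the far-field property, the remaining kernel and its $T$-derivatives are $\lesssim x'y'(1+|z'|)^{-6}$. This part satisfies the claimed bounds. The term $\Lambda_0[g]$ also satisfies the bound in (d). It remains to estimate $(\phi_y,-\phi_x/y)$.

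The potential commutes with $\partial_x$, and
$$|\nabla\phi[f]|+|\phi[f]|/y\lesssim\sup y'^{\,1-\varepsilon}|f(z')|,$$
because $y'^{\,\varepsilon-1}/|z-z'|$ is integrable on the box, uniformly in $z$. This proves (b).

Use $\phi_{yy}=-f-\phi_{xx}$ to eliminate repeated $y$-derivatives. Then $T^j(\phi_y,\phi_x/y)$ is a combination, with bounded coefficients, of $y\,\partial^if(z)$, $\nabla\phi[\partial_x^if]$ and $\phi[\partial_x^if]/y$ with $i\le j$. This proves (a).

Finally, with $\delta=|z-z'|$, the kernel of $(\phi_y,\phi_x/y)$ is $\lesssim y'\delta^{-1}(\delta+y)^{-2}$. In (c) we have $\delta+y\ge y'\gtrsim e^{-2v_0}$. In (d) we have $y'\le4ye^{-2(s_0-s)}$. Integration gives both claims. ∎

Consequently, if $g$ is supported in $\{m\ge0,\ s\le L\}$ with $L\ge1$, then
$$\|V[g]\|_{C^j}\lesssim L\|g\|_{C^j}, \tag{3.6}$$
$$\|V[g]\|_{C^j}\lesssim Le^{-2(1-\varepsilon)v_0}\|g\|_{C^{j+1}}\quad\text{if }|v|\ge v_0\text{ on }\operatorname{supp}g, \tag{3.7}$$
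$$\Big|V[g]-\mathbf e\,\frac2\pi\int_0^mg^{\rm d}\Big|\lesssim\|g\|_\infty+L\|\partial g\|_\infty, \tag{3.8}$$
$$|\partial V[g]|\lesssim|g^{\rm d}(m)|+L^{1/2}\|\partial g\|_\infty+e^{-L^{1/2}}\|g\|_{C^2}. \tag{3.9}$$
For (3.9), split $Dg$ at $|v|=L^{1/2}$ and apply (b) and (c) to the two parts.

**Energy inequality.** Let $b$ be Lipschitz, divergence-free and compatible with the symmetry. Suppose that $g$ solves $\partial_tg+(b+u[g])\cdot\nabla g=0$, and that $g^\sharp$ solves the same equation with right side $f$. Testing the difference against its stream function gives
$$\frac d{dt}\|u[g-g^\sharp]\|_2\le\big(\|\nabla b\|_\infty+\|\nabla u[g^\sharp]\|_\infty\big)\|u[g-g^\sharp]\|_2+\|u[f]\|_2, \tag{3.10}$$
where gradients are measured in the operator norm. We are free to modify $b$ outside the supports of $g$ and $g^\sharp$.

## 4. A model flow with reversing strain

Set
$$\ell=\frac{1-41\gamma}3\approx0.332,\qquad d=2\ell-4\gamma\approx0.664 .$$
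Fix a smooth function $Q$ with $Q'\in C_c^\infty(0,1)$ and
$$Q(0)=0,\qquad Q(\tfrac13)=1-\gamma,\qquad Q(\tfrac23)=\ell,\qquad Q(1)=d .$$
We require $Q$ to be monotone between these points, and strictly so within $[\frac14,\frac34]$. Its total variation is less than $2$. Fix also:

- nonnegative $F^\pm\in C_c^\infty(0,1)$ with $F^+-F^-=Q'/2$, and with $F^-$ constant on $[\frac14,\frac34]$;
- smooth steps $\Phi^+$ and $\Phi^-$ that increase from $0$ to $1$ within compact subsets of $(0,\frac12)$ and $(\frac12,1)$ respectively;
- a smooth nonincreasing $\chi$ that equals $1$ on $(-\infty,\frac14]$ and $0$ on $[\frac34,\infty)$.

Let $\tau_n=\sum_{i=n}^{J+100}(\varepsilon A_i)^{-1}$. The *window* $W_n=[\tau_{n+1},\tau_n]$ has local time $\hat t=\varepsilon A_n(t-\tau_{n+1})\in[0,1]$. Windows occur in decreasing order of their index. We work on $[0,\tau_{n_0}]\subset[0,\varepsilon]$.

For $n_0\le n\le J+100$ put $f_n^+=\chi(\hat t)+A_nF^+(\hat t)$ and $f_n^-=A_nF^-(\hat t)$, using the local time of $W_n$. Put $f^+_{n_0-1}=1$ and $f^-_{n_0-1}=0$. Define
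$$\Gamma(t,m)=\sum_n\varepsilon L_n\Big[f_n^+(t)\,\Phi^+\Big(\frac{m-L_n}{\varepsilon L_n}\Big)-f_n^-(t)\,\Phi^-\Big(\frac{m-L_n}{\varepsilon L_n}\Big)\Big].$$

The *model flow* is $\dot\xi=\Gamma(t,m)\mathbf e$, that is, $\dot s=0$ and $\dot v=\Gamma$. Incoming points satisfy $\dot m=\Gamma(t,m)$, and outgoing points satisfy $\dot m=-\Gamma(t,m)$.

In $W_j$ the model field has the following properties.

- $0\le\Gamma\le2m$ for $0\le m\le L_j$.
- $\Gamma\ge0$ if $m\le(1+\frac\varepsilon2)L_j$ or if $\hat t\notin(\frac13,\frac23)$.
- $\int_{W_j}\sup_m|\Gamma|\,dt\le CL_j$.
- In the *core* $\{m\ge L_{j+1}\}$, $\Gamma$ is independent of $m$, and
$$0\le2\int_{\tau_{j+1}}^t\Gamma\,dt'=(Q(\hat t)+O(\varepsilon))L_j. \tag{4.1}$$

We call the index $n$ *alive* until time $\tau_{\max(n-k,n_0)}$. Its life meets only $\lesssim1$ windows with $L_j\le3ML_n$. Therefore
$$\int_{\text{life of }n}\ \sup_{m\le3ML_n}\big(|\partial_m\Gamma|+|\Gamma|/L_n\big)\,dt\lesssim1 . \tag{4.2}$$

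### Model shells

**Lemma 6.** There are Lipschitz functions $\varpi_n$, transported by the model flow, with the following properties while $n$ is alive.

(a) $\frac2\pi\sum_n\varpi_n^{\rm d}=\partial_m\Gamma$ and $|\varpi_n|\le CA_n$. The support of $\varpi_n$ has levels in $[L_n+cL_n,\,L_{n+1}-cL_n]$.

(b) $|\partial\varpi_n|\lesssim A_n^2/L_n$. In the strip $|v|\le L_n^{4/5}$, we have $|\partial\varpi_n|\lesssim1/L_n$ before $W_n$, and $\varpi_n=0$ after $W_n$.

(c) During $W_j$, the support of $\varpi_n$ satisfies $v\ge-3\varepsilon L_n$ and $0.9\min(L_n,L_j)\le m\le L_{j+2}$. It is outgoing after $W_n$.

*Proof.* We first record a flushing property. In $W_j$, for $\hat t\in[\frac14,\frac13]$, the speed at depths $m\ge(1+\frac\varepsilon2)L_j$ is at least the core speed. The core displacement over this interval is at least $L_j/C$, which is much larger than $\varepsilon L_j$.

Hence an outgoing point with $m\le L_{j+2}$ at $\hat t=\frac14$ reaches $m<(1+\frac\varepsilon2)L_j$ before the strain reverses. Its depth never increases during the window. The same statement holds backward in time for incoming points at $\hat t=\frac34$.

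Write $\phi^\pm(s)=\frac\pi2(\Phi^\pm)'((s-L_n)/(\varepsilon L_n))$. If a trajectory meets the diagonal $v=0$ at a time $t'\le\tau_n$, give it the value
$$\phi^+(s)f_n^+(t')-\phi^-(s)f_n^-(t').$$
This is consistent. Where $\phi^+\ne0$, the speed on the diagonal is at least $\varepsilon L_{n-1}$, so there is only one crossing. Where $\phi^-\ne0$, flushing shows that repeated crossings all have $\hat t\in(\frac14,\frac34)$, and there $f_n^-$ is constant.

Give initially outgoing trajectories the value $\phi^+(s)\chi(|v|/(4\varepsilon L_n))$, with $v$ evaluated at $t=0$. Give all remaining trajectories the value $0$. For $n=n_0-1$, use the cutoff formula for all initial $v$.

Flushing in later windows prevents any return to the diagonal, which gives (a). By (4.2), the model flow is bi-Lipschitz on these levels with constant $\lesssim1$. Wherever the assigned value depends on $t'$, the crossing speed is $\gtrsim L_n$. Since $|\partial_tf_n^\pm|\lesssim A_n^2$, we get $|\partial\varpi_n|\lesssim A_n^2/L_n$.

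Near and outside the ends of $W_n$, the functions $f_n^\pm$ are constant. A point crosses the strip in time $\lesssim L_n^{-1/5}\ll1/A_n$. This gives the rest of (b).

The upper bound on $m$ in (c) follows from flushing. The other bounds follow from $\Gamma\le2m$ at depths $m\le L_j$ and from $\tau_{n_0}\le\varepsilon$. ∎

### Packet centres

For $n_0\le n\le J$, let $\xi_n(t)$ be the model trajectory with level $s_n=ML_n$ and $v_n(\tau_{n+1})=0$. Thus $s_{n+1}-s_n=\gamma L_n$. Put $T_n=\tau_{n+101}$, so that $T_J=0$.

In the coordinates $\xi$, let $\mathcal P_n(t)$ be the ball of radius $L_n^{3/4}$ about $\xi_n(t)$. Let $\mathcal G_n(t)$ be the $L_n^{3/4}$-neighbourhood of $\operatorname{supp}\varpi_n(t)$. Distances in the next lemma are physical distances.

**Lemma 7.** The following hold for living indices and $t\in W_j$.

(a) If $|j-n|\le200$, then $m_n\ge(M-C)L_n$ and
$$2v_n=\big((n-j)d+Q(\hat t)+O(\varepsilon)\big)L_n .$$
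The centre is incoming in all earlier windows and outgoing in all later ones.

(b) If $t\le T_n$ and $i\le n$, then $2v_i\le-\min(ML_i,62L_n)$.

(c) We have $m_n\ge0.9\min(L_n,L_j)$. If $L_j\ge\frac32L_n$, then $m_n\le2L_n$.

(d) The $y$-coordinate of centre $n+1$ is at most $e^{-cL_n}$ times that of centre $n$. Points $z,z'$ in different sets $\mathcal P_i$ satisfy $|z-z'|\ge\max(|z|,|z'|)/C$.

(e) $\operatorname{dist}(\mathcal P_n,\mathcal G_i)\ge e^{-4L_n}$ for every $i$. If $t\le T_n$ and $z\in\mathcal P_n$, then also $\operatorname{dist}(z,\mathcal G_i)\ge|z|N_n^{-1/4}$.

*Proof.* **(a)–(c).** The formula in (a) follows from (4.1), since $M$ is large. In any later window, the depth of an outgoing point stays below the larger of its starting value and $CL_j$. So the centre remains outgoing.

Now follow the centre backward from $\tau_{n+1}$. As long as it stays in the core, (4.1) gives
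$$-2v_n\ge0.66\,(L_{n+1}+\dots+L_j)-1.01L_j\qquad\text{in }W_j. \tag{4.3}$$
In the core we have $-v_n\le\gamma L_n/\varepsilon$. So this can continue only while $L_j\le1.01L_n$.

Let $W_{j_*}$ be the first window, going backward, in which the centre is not always in the core. During it, $m_n\le CL_n$. The displacement in (4.1) is nonnegative, so $m_n\le L_{j_*+1}$ at the start of that window. At all earlier times the centre has speed between $0$ and $2m_n$. These facts prove (b), (c) and the rest of (a). The lower bound in (c) again uses $\Gamma\le2m$ for $m\le L_j$.

**(d).** When (a) applies to both centres, their $y$-ratio is $N_n^{-(\ell-\gamma)+O(\varepsilon)}$ and their $x$-ratio is $N_n^{\ell-3\gamma+O(\varepsilon)}$. Earlier, $-\log y$ solves the same scalar equation for both centres. Later, $-\log x$ does. By (4.2), the corresponding gap remains at least $cL_n$. Together with $s_{n+1}>s_n$, this gives the first claim.

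Let $z\in\mathcal P_n$ and $z'\in\mathcal P_i$ with $i>n$. Then $y'\ll y$. If $v_n\le-L_n$, then $x\ll y$. Otherwise $j\le n+4$, and the gaps just described give $x\ll x'$. Either case gives the second claim.

**(e).** Incoming points of $\mathcal G_i$ have $v\ge-4\varepsilon m$. Hence all points of $\mathcal G_i$ with depth at most $ML_n+1$ have $x'/y'\ge N_n^{-9\gamma}$. For $t\le T_n$, points of $\mathcal P_n$ have $x/y\le N_n^{-60}$. This proves the second claim. It also proves the first for $t\le T_n$ at depths $m\le3L_n$. At greater depths, (c) and Lemma 6(c) place all shells at depth less than $2L_n$.

Let $t\ge T_n$. Shells with $i\le n+100$ have $\min(x',y')\ge e^{-3L_n}$, while $\min(x,y)\le e^{-(M-1)L_n}$ on $\mathcal P_n$. Shells with larger index are outgoing and have $-\log x'\le2L_n$. Their lead over $\xi_n$ in $\log x$ is at least $cL_n$, first by (a) and afterward by (4.2). ∎

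## 5. The Euler flow follows the model

Let $\omega_n(0)$ be the mollification of $\varpi_n(0)$ at unit scale in $\xi$. Put $a_n=N_n^{-7\gamma}$. Call a smooth function $\rho_n(0)$ an *allowed packet* if
$$|\rho_n(0)|\le a_n,\qquad|\partial\rho_n(0)|\le N_n^2,\qquad\operatorname{supp}\rho_n(0)\subset\{|\xi-\xi_n(0)|\le L_n^{1/3}\}.$$

In the *truncated system*, each shell and packet is transported by the total velocity of the living shells and packets, and is deleted at the end of its life. Between deletions their sum is a smooth Euler solution. We remove the deletions in Section 8. Write $V^{\rm sh}$ and $u^{\rm sh}$ for the total field of the living shells.

**Lemma 8.** For any collection of allowed packets, some of which may be zero, the truncated system satisfies:

(a) $\operatorname{supp}\omega_n\subset\mathcal G_n$ and $\|\partial\omega_n\|_\infty\le L_n^{-0.9}$.

(b) In $W_j$,
$$|V^{\rm sh}-\Gamma\mathbf e|\lesssim\min(1+m_+,L_j)^{1/4},\qquad|\partial V^{\rm sh}|\lesssim1+|\partial_m\Gamma| .$$

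(c) $\operatorname{supp}\rho_n\subset\mathcal P_n$ and $\|\nabla u[\rho_n]\|_\infty\lesssim a_nL_n$.

*Proof.* Track all trajectories that start within $L_n^{2/3}$ of $\operatorname{supp}\varpi_n(0)$. Let $d_n(t)$ be the largest $\xi$-distance between such a trajectory and its model counterpart. We use a continuity argument with the assumptions
$$d_n\le L_n^{1/3},\quad\|\partial\omega_n\|_\infty\le L_n^{-0.9},\quad\|\omega_n\|_{C^2}\le e^{L_n^{0.2}},\quad\operatorname{supp}\rho_n\subset\mathcal P_n,\quad\sum_n\|\nabla u[\rho_n]\|_\infty\le1 .$$
We improve each of them.

**Fields.** We have $\|\rho_n\|_2\le e^{-(M-1)L_n}$. By (3.4) and Lemma 7(e),
$$\|V[\rho_n]\|_{C^2(\mathcal G_i)}\le e^{-ML_n/2}. \tag{5.1}$$

The boundary of the tracked set never meets $\operatorname{supp}\varpi_n(t)$. So the tracked set contains the supports of both $\varpi_n$ and $\omega_n$. Along a tracked trajectory,
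$$|\omega_n-\varpi_n|\lesssim A_n^2/L_n+(\text{trajectory error})\cdot(\text{local Lipschitz constant of }\varpi_n). \tag{5.2}$$
In particular this difference is $\lesssim L_n^{-1/2}$. Summing (3.9) over the shells gives the bound for $\partial V^{\rm sh}$ in (b).

Shells with $L_i\ge2m+10$ contribute $\lesssim e^{-L_i/3}$ to $V^{\rm sh}$, by Lemma 5(b) and the definition of $\Lambda_m$. Applying (3.8) to the other shells gives
$$|V^{\rm sh}-\Gamma\mathbf e|\lesssim\min(1+m_+,L_j)^{0.1}+\sum_i\int_0^m|\omega_i^{\rm d}-\varpi_i^{\rm d}| . \tag{5.3}$$

**Derivatives.** By (4.2), (5.1) and the bound for $\partial V^{\rm sh}$, we get $\|\partial\omega_n\|_\infty\lesssim A_n^2/L_n$.

Put $H_n=\|\omega_n\|_{C^2}$. On $\mathcal G_n$, a shell with $i>n$ contributes $\lesssim e^{-cL_i}H_i$ to $\partial^2V$, by Lemma 5(a),(d). A shell with $i\le n$ contributes $\lesssim L_iH_i$, by (3.6). Hence
$$\dot H_n\lesssim A_nH_n+L_n^{-0.9}\Big(1+\sum_{i\le n}L_iH_i\Big)\lesssim L_n^{0.1}\big(1+\max_{i\le n}H_i\big).$$
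Thus $\log(1+H_n)\lesssim L_n^{0.1}$.

**Trajectories.** On $\mathcal G_n$, only indices $i\le n$ contribute to the sum in (5.3). Before $W_n$, Lemma 6(b) and (5.2) give
$$\dot d_n\lesssim L_n^{0.1}+\sum_{i\le n}d_i .$$
Gronwall's inequality for $\max_{i\le n}d_i/L_i^{0.1}$ gives $d_n\lesssim L_n^{0.1}$.

During $W_n$, weight the error of a trajectory of initial level $\sigma$ by $e^{-\sqrt{A_n}\,\sigma/L_n}$. Let $E$ be the supremum of the weighted errors. Levels change by at most $L_n^{1/3}$, and the integral in (5.3) stops at the depth of the trajectory. Integrating the weight therefore gains a factor $L_n/\sqrt{A_n}$:
$$\dot E\lesssim L_n^{0.1}+\Big(A_n+\frac{A_n^2}{L_n}\cdot\frac{L_n}{\sqrt{A_n}}\Big)E .$$
The window has length $\lesssim1/A_n$, and $\sqrt{A_n}\le n^{3/4}=o(\log L_n)$. Hence $d_n\lesssim L_n^{0.2}$ throughout $W_n$.

Now (5.2) and (5.3) give the first bound in (b), since shells vanish on the diagonal after their windows. That bound and (4.2) give $d_n\lesssim L_n^{1/4}$ for the rest of the life of $n$.

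**Packets.** By (b) and (4.2), packet $n$ stays within $\xi$-distance $\lesssim L_n^{1/3}$ of its centre. By (3.3), (b) and Lemma 6(c),
$$\int_{\text{life of }n}\ \sup_{m\le3ML_n}|\nabla u^{\rm sh}|\,dt\lesssim L_n . \tag{5.4}$$
Hence $\log(e+\|\nabla\rho_n\|_\infty)\lesssim L_n$, and (3.2) gives (c). For large $n_0$, all the assumptions have been strictly improved. ∎

By (3.3), the total velocity of the truncated system satisfies
$$\int_{W_j}\|\nabla u\|_\infty\,dt\le C_0L_j, \tag{5.5}$$
where $C_0$ is absolute. In particular, $C_0$ does not depend on $k$.

## 6. Preparing the packets

Fix a nonzero $h\in C_c^\infty((1,2)^2)$ with $0\le h\le1$. Let $(x_n^*,y_n^*)$ be the physical position of $\xi_n(T_n)$. With $X=x/x_n^*$ and $Y=y/y_n^*$, define
$$\rho_n^*=a_nh(X,Y)\cos(N_nX)\quad(n<J),\qquad\rho_J^*=a_Jh(X,Y)\cos(N_JX-\kappa XY^2).$$
The *seed* is $\kappa=N_J^{-5\gamma+e_J}$, where $|e_J|\le\gamma/100$. We take $\rho_J(0)=\rho_J^*$.

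The next lemma compensates in advance for the distortion that a packet undergoes before time $T_n$. One choice of data works for every seed.

**Lemma 9.** There are allowed packets $\rho_n(0)$, $n_0\le n<J$, independent of $\kappa$, such that
$$\|\rho_n(T_n)-\rho_n^*\|_\infty\le N_n^{-117}$$
for every seed. Moreover, $\operatorname{supp}\rho_n(T_n)$ lies within $\xi$-distance $N_n^{-1}$ of $\operatorname{supp}\rho_n^*$.

*Proof.* We choose the packets in increasing order of $n$. Write $N=N_n$, $L=L_n$, $a=a_n$, and let $t\le T_n$.

Primes refer to the truncated system with all the shells and only the packets $i<n$, which are already chosen. Its total field is $V'$. We compare it with any system obtained by adding allowed packets $i\ge n$. Let $V^{\rm ex}=V-V[\rho_n]$ in that system.

**Step 1: regularity.** Both $W=V'$ and $W=V^{\rm ex}$ satisfy
$$\int_0^{T_n}\sup_{\mathcal P_n}|\partial W|\,dt\lesssim1,\qquad\sup_{\mathcal P_n}|\partial^jW|\lesssim N^j\quad(j\ge2). \tag{6.1}$$
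For the shells, use Lemma 8(b) and harmonicity in the discs of relative radius $N^{-1/4}$ from Lemma 7(e). For the packets, (3.5) and Lemma 7(d) give, on $\mathcal P_n$,
$$|\partial^jV[\rho_i]|\lesssim e^{CL_i^{3/4}}\cdot\begin{cases}e^{-4|v_i|},&i<n,\\ e^{-4|v_n|-4(s_i-s_n)},&i>n.\end{cases} \tag{6.2}$$

**Step 2: the two external fields almost agree.** We claim that
$$|V^{\rm ex}-V'|\le N^{-120}\quad\text{on }\mathcal P_n. \tag{6.3}$$
Let $\mathcal S=\{i:L_i\le L/4\}$, and set
$$E=\sum_i\|\omega_i-\omega_i'\|_2+\sum_{i\in\mathcal S}e^{8L_i}\|u[\rho_i-\rho_i']\|_2 .$$
For $i\in\mathcal S$, Lemma 7 shows that $\mathcal P_i$ has depth less than $3L_i$. It also lies at distance at least $e^{-4L_i}$ from all other vorticity. By (3.4), these packet differences produce a field $\lesssim E$ on all other supports.

The transport equations give
$$\frac d{dt}\|\omega_i-\omega_i'\|_2\le L_i^{-0.9}\|V-V'\|_{L^2(\mathcal G_i)}.$$
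By (3.1) and (5.1), the sum of these terms is $\lesssim E+N^{-M/8}$.

For $i\in\mathcal S$, apply (3.10) after cutting off the stream function of the shells at depth $3L_i$. The growth rate is at most $CL_i$. The source is at most $\|\rho_i'\|_2$ times the supremum, on $\mathcal P_i$, of the difference of the external velocities. It is therefore
$$\lesssim e^{-(M-9)L_i}(E+N^{-M/8}).$$

Altogether $\dot E\le CLE+N^{-M/9}$, and deletions only decrease $E$. Hence $E\le N^{-M/10}$. By (3.4), the shells and the packets in $\mathcal S$ contribute $\lesssim N^8E$ to (6.3). By (6.2) and Lemma 7(b), the other packets contribute at most $N^{-122}$. This proves the claim.

**Step 3: a smoothed equation.** Let $S$ be convolution in $\xi$ at scale $N^{-3}$. We take its kernel smooth and compactly supported, with integral one and vanishing moments of orders $1,\dots,r$. For either field $W$, consider
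$$\partial_t\rho+(W+V[S\rho])\cdot\partial\rho=0 . \tag{6.4}$$
Solutions with $|\rho|\le a$ are confined near $\xi_n$, as in Lemma 8.

Put $\|\rho\|_{(j)}=\sum_{i\le j}N^{-2i}\|\partial^i\rho\|_\infty$. Since $|v|\ge30L$ on $\mathcal P_n$, estimate (3.7) gives
$$\|\partial^jV[S\rho]\|_\infty\lesssim N^{2j-25}\|\rho\|_{(j)} . \tag{6.5}$$
Differentiating (6.4), and using (6.1) and (6.5), we find
$$\Big|\frac d{dt}\|\rho\|_{(r)}\Big|\lesssim\Big(1+\sup_{\mathcal P_n}|\partial W|+\|\rho\|_{(r)}\Big)\|\rho\|_{(r)} .$$
So a bound $\|\rho\|_{(r)}\lesssim a$ propagates in both directions of time.

Let $\tilde\rho$ solve (6.4) with $W=V'$ and $\tilde\rho(T_n)=\rho_n^*$. We define $\rho_n(0)=\tilde\rho(0)$. This is an allowed packet, independent of $\kappa$. Every derivative of the velocity in (6.4) is bounded on the support in terms of $n$ and the order. Hence the same is true of every derivative of $\rho_n(0)$.

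**Step 4: comparison with the true packet.** Let $\hat\rho$ solve (6.4) with $W=V^{\rm ex}$ and datum $\rho_n(0)$. It solves the exact equation for $\rho_n$ with error
$$|V[(1-S)\hat\rho]\cdot\partial\hat\rho|\le N^{3-r}.$$
Apply (3.10), cutting off the stream function of the shells at depth $2ML$. By (5.4), the growth factor is a power of $N$ that does not depend on $r$. We also have $\|u[g]\|_\infty^2\le C\|u[g]\|_2\|g\|_\infty$, and $\min(x,y)\ge N^{-3M}$ on $\mathcal P_n$. For large $r$ it follows that
$$|V[\rho_n]-V[S\hat\rho]|\le N^{-200}\quad\text{on }\mathcal P_n .$$

Next, (6.3) and (6.5) give
$$\frac d{dt}\|\hat\rho-\tilde\rho\|_\infty\lesssim N^2\big(N^{-120}+N^{-25}\|\hat\rho-\tilde\rho\|_\infty\big).$$
So the fields transporting $\rho_n$ and $\tilde\rho$ differ by $\lesssim N^{-120}$ on $\mathcal P_n$. Both conclusions follow from this, (6.1) and $|\partial\tilde\rho|\le N^2$. ∎

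The data are now fixed, and Proposition 4(i),(ii) hold.

## 7. Transmission from one packet to the next

When $n$ is fixed, we write $N=N_n$ and $a=a_n$. The notation $f\preceq g$, or $f=\widetilde O(g)$, means $|f|\le N^{C\varepsilon}g$.

### 7.1. The moving frame

For $t\in[T_n,\tau_n]$, let $\alpha_n(t)$ be the value of $\partial_xu_1$ at the origin generated by the shells and by the packets $i<n-20$. Define $x_n,y_n$ by
$$\dot x_n=\alpha_nx_n,\qquad\dot y_n=-\alpha_ny_n,\qquad(x_n,y_n)(T_n)=(x_n^*,y_n^*).$$
Put $\lambda=\lambda_n=x_n/y_n$. By Lemma 8, $\alpha_n$ differs from the core value of $\Gamma$ by $\lesssim L_n^{1/4}$. Thus in $W_j$, whenever the frames involved are defined,
$$\lambda_n=N^{(n-j)d+Q(\hat t)+O(\varepsilon)},\qquad\frac{y_{n-1}}{y_n}=N^{\ell-\gamma+O(\varepsilon)},\qquad\frac{x_n}{x_{n-1}}=N^{\ell-3\gamma+O(\varepsilon)} . \tag{7.1}$$

We mark the following times in $W_n$.

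| Time | Definition | Exponent of $N$ in $\lambda_n$, up to $O(\varepsilon)$ |
|---|---|---|
| $t_n'$ | $Q=0.6$ on the first rise | $0.6$ |
| peak | $\hat t=1/3$ | $1-\gamma$ |
| $t_n$ | $Q=1-16\gamma$ on the descent | $1-16\gamma$ |
| trough | $\hat t=2/3$ | $\ell$ |
| $\tau_n$ | $\hat t=1$ | $d$ |

Before $W_n$ we have $\lambda_n\preceq N^{0.34}$. Write $\lambda_*=N^\ell$.

Let $\Omega=\Omega_n(t,X,Y)=\rho_n(t,x_nX,y_nY)$. With $\nabla$ now acting on $(X,Y)$,
$$\partial_t\Omega+(U[\Omega]+U_n)\cdot\nabla\Omega=0,\qquad U[\Omega]=(\Psi_Y,-\Psi_X),\qquad-(\lambda^{-1}\partial_X^2+\lambda\partial_Y^2)\Psi=\Omega . \tag{7.2}$$
Here $U_n$ is the external velocity in the frame, with the linear strain removed.

Put $\mathcal K=[\frac12,3]^2$. We use two norms:
$$\|\Omega\|_\lambda^2=\int\lambda^{-1}\Psi_X^2+\lambda\Psi_Y^2,\qquad\|\Omega\|_*=\sup_{\|\phi\|_{C^2}\le1}\int\phi\,\Omega .$$
The first is the physical $L^2$ norm of the velocity, divided by the constant $x_ny_n$. For $f$ supported in $\mathcal K$,
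$$\|f\|_\lambda\le C\min(\lambda,\lambda^{-1})^{1/2}\|f\|_\infty,\qquad\|f\|_*\le C\max(\lambda,\lambda^{-1})^{1/2}\|f\|_\lambda . \tag{7.3}$$

The velocity of the shells is harmonic in $|z|<e^{-3L_n}$. In (3.10), keep its linear part and cut off the remaining stream function outside $|z|\le e^{-4L_n}$. This gives the following. If $\Omega^\sharp$ is supported in $\mathcal K$, solves (7.2) with error $f$, and has physical velocity gradient at most $1$, then
$$\frac d{dt}\|\Omega-\Omega^\sharp\|_\lambda\le\Big(\frac{|\dot\lambda|}{2\lambda}+C\Big)\|\Omega-\Omega^\sharp\|_\lambda+\|f\|_\lambda . \tag{7.4}$$
The gradient condition holds for both comparison functions used below, by (3.2). On any subinterval of $[T_n,\tau_n]$, the variation of $\log\lambda$ equals $L_n$ times the corresponding variation of $Q$, up to $O(\varepsilon)L_n$.

**Lemma 10.** All derivatives of $U_n$ are $\lesssim1$ on $\mathcal K$. Call packet $i\ne n$ a *neighbour* at time $t$ if $n-20\le i\le n+1$ and $t\in[T_i,\tau_i]$.

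A neighbour contributes $\preceq\lambda_i^{-2}$ to $U_n$. If $\operatorname{supp}\Omega_i\subset\mathcal K$, it also contributes $\preceq\|\Omega_i\|_*$. All other contributions together are $\preceq N^{-1.2}$.

*Proof.* We use (3.5) and Lemma 7(d). They give the derivative bounds for the packet fields and both bounds for neighbours.

Suppose $g$ is supported in $|z'|\ge\delta\ge2|z|$. By evenness of the far-field kernel, $V[g]$ minus its value at the origin is $\lesssim\|g\|_\infty|z|^2/\delta^2$, and so are its derivatives. For the shells and for the packets $i<n-20$, we have $|z|/\delta\preceq N^{-5}$.

A packet $i\ge n+2$ contributes $\lesssim L_i^{3/2}\sup(y'/y)^2$. By Lemma 7(a),(d), these terms sum to $\widetilde O(N^{-4(\ell-\gamma)})$.

A packet with $n-20\le i<n$ contributes $\preceq N^{-120}$ before $T_i$. Packet $n+1$ contributes $\preceq N^{-2d}$ after $\tau_{n+1}$. ∎

Interpolation with the bounded higher derivatives transfers all our sup-norm bounds on $U_n$, and on its parts, to their derivatives, with a loss of $N^{C\varepsilon}$. The same holds for time-integrated bounds.

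Our bootstrap assumption up to a time $\bar t\le\tau_n$ is
$$\int_{T_n}^{\bar t}\|U_n\|_{L^\infty(\mathcal K)}\,dt\le N^{-1-2.9\gamma}. \tag{$B_n$}$$
Together with Lemmas 8(c) and 9, it keeps $\operatorname{supp}\Omega_n$ inside $\mathcal K$.

### 7.2. A tilted wave creates a mean flow

Define the accumulated phase
$$\Theta(t)=N\int_{T_n}^t(U_n)_1\,dt',$$
with $\kappa XY^2$ added when $n=J$. Put
$$H=XYh^2,\qquad\mu(t)=\sup_{[T_n,t]}\big(\lambda N^{-2}+\lambda^3N^{-3}\big).$$

**Lemma 11.** Assume $(B_n)$.

(a) For $t\le\min(\bar t,t_n)$ we have $\|\Omega(t)\|_*\preceq N^{-2}+\mu(t)$. In particular, $\|\Omega(t)\|_*\preceq N^{-1.2}$ for $t\le\min(\bar t,t_n')$.

(b) Suppose also that $\bar t\ge t_n$, and that on $[\tau_{n+1},t_n]$
$$\Theta=\vartheta X+\kappa_nXY^2+\widetilde O(N^{-6.9\gamma}),\qquad\kappa_n=N^{-5\gamma+e_n},\quad|e_n|\le\gamma/100, \tag{7.5}$$
for some constant $\vartheta$. Then there is $\zeta=N^{-22\gamma+e_n+O(\varepsilon)}$ such that, at time $t_n$,
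$$\|\Omega-\zeta H_{YY}\|_\lambda\preceq\zeta N^{-\gamma/2}\lambda^{-1/2}. \tag{7.6}$$

*Proof.* We construct an approximate solution $P(t,X,Y,\varphi)$, evaluated at $\varphi=NX$. The profile $P$ is $2\pi$-periodic in $\varphi$ and supported in $\operatorname{supp}h$. Write $P=P^{\rm o}+P^{\rm m}$, where $P^{\rm m}=\langle P\rangle$ is the average in $\varphi$.

Bounds on profiles include derivatives in $(X,Y,\varphi)$. Only an absolute number of derivatives and iterations is needed.

**Velocities.** By (3.7), the map $P^{\rm m}\mapsto U[P^{\rm m}]$ has size $\widetilde O(\min(\lambda,\lambda^{-1}))$.

For the oscillating part, replace $\partial_X$ by $\partial_X+N\partial_\varphi$. Use the truncated Neumann series
$$\Psi^{\rm o}=-\frac\lambda{N^2}\sum_{l=0}^{l_0}(-\partial_\varphi^{-2}\mathcal L)^l\partial_\varphi^{-2}P^{\rm o},\qquad\mathcal L=\frac2N\partial_X\partial_\varphi+\frac1{N^2}\partial_X^2+\frac{\lambda^2}{N^2}\partial_Y^2 .$$
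Since $\lambda/N\preceq N^{-\gamma}$, an absolute choice of $l_0$ makes the error in the Poisson equation $\preceq N^{-300}$. By (3.6), the same bound holds for the error in the velocity.

The self-interaction of the wave is
$$\mathcal N=\Psi^{\rm o}_YP^{\rm o}_X-\Psi^{\rm o}_XP^{\rm o}_Y+N(\Psi^{\rm o}_YP^{\rm o}_\varphi-\Psi^{\rm o}_\varphi P^{\rm o}_Y).$$
It is a quadratic expression in $P^{\rm o}$ with coefficients $\widetilde O(\lambda/N)$.

Its average is smaller. The average of the last term is $N\partial_Y\langle\Psi^{\rm o}P^{\rm o}_\varphi\rangle$, and $\langle\partial_\varphi^{-2}P^{\rm o}\cdot P^{\rm o}_\varphi\rangle=0$. So, up to a quadratic expression with coefficients $\widetilde O(\lambda/N^2)$,
$$\langle\mathcal N\rangle=\partial_Y\mathcal B(P^{\rm o}),\qquad\mathcal B(P)=\sum_{l=1}^{l_0}(-1)^{l+1}\Big(\frac\lambda N\Big)^{2l+1}\big\langle\partial_Y^{2l}\partial_\varphi^{-2l-2}P\cdot P_\varphi\big\rangle . \tag{7.7}$$

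**Iteration.** The feedback from the wave to the mean and back to the wave has size
$$q(t)=\sup_{[T_n,t]}a^2N\mu\min(\lambda,\lambda^{-1}).$$
Before $W_n$ we have $\mu\preceq N^{-1.66}$. Up to the peak, $q\preceq N^{-16\gamma}$. On the descent, $q\preceq N^{1-17\gamma}/\lambda$. Hence, for $t\le t_n$,
$$q\preceq N^{-\gamma},\qquad(\lambda/N)^3q\preceq N^{-19\gamma}. \tag{7.8}$$

Apply Picard iteration to the time-integrated profile equation, starting from the profile of $\rho_n^*$. Measure increments of $P^{\rm o}$ in units of $a$, and increments of $P^{\rm m}$ in units of $a^2\mu(t)N^{\gamma/2}$. In these units, the terms of the difference equation have the following sizes, up to factors $N^{C\varepsilon}$.

| Term | Size |
|---|---|
| transport by $U_n$, by $(B_n)$ | $N^{-2.9\gamma}$ |
| effect of a wave increment on the mean, by (7.7) | $N^{-\gamma/2}$ |
| transport of the wave by the mean | $qN^{\gamma/2}$ |
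| all other terms | $a$ |

Each iteration therefore gains a factor $\widetilde O(N^{-\gamma/2})$. After an absolute number of iterations, the error in (7.2) is $\preceq N^{-200}$ in $L^1_tL^\infty$.

The integrated equations then give $P^{\rm m}\preceq a^2\mu$ and
$$P^{\rm o}=ah(\cos\varphi+\Theta\sin\varphi)+a\,\widetilde O(N^{-5.8\gamma}+q). \tag{7.9}$$
The term $N^{-5.8\gamma}$ covers the second order in the external phase and the self-interaction of the wave.

**Comparison.** The interval $[T_n,\tau_n]$ consists of 101 windows, and $Q$ has variation less than $2$. So the growth factor in (7.4) is $\preceq N^{101}$. Lemma 9 and (7.3) give
$$\|\Omega-P\|_\lambda\preceq N^{-16}\lambda(T_n)^{1/2}.$$
Since $\max(\lambda,\lambda^{-1})\preceq\lambda(T_n)^{-1}$, we also have $\|\Omega-P\|_*\preceq N^{-16}$. Two integrations by parts in $X$ give $\|P^{\rm o}\|_*\preceq N^{-2}$. This proves (a).

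**The mean.** A direct calculation gives
$$\mathcal B\big(ah(\cos\varphi+\Theta\sin\varphi)\big)=\frac{a^2}2\sum_{l=1}^{l_0}\Big(\frac\lambda N\Big)^{2l+1}h\big[\Theta\,\partial_Y^{2l}h-\partial_Y^{2l}(\Theta h)\big].$$
The term $\vartheta X$ drops out of every summand. For $l=1$, the term $\kappa_nXY^2$ gives $-a^2\kappa_n(\lambda/N)^3H_Y$.

The mean created before $W_n$ is $\preceq N^{-1.66}$. The mean interacting with itself contributes $\preceq N^{-34\gamma}$. Therefore (7.5) and (7.7)–(7.9) give
$$P^{\rm m}(t_n)=\zeta H_{YY}+\widetilde O(N^{-22.8\gamma}),\qquad\zeta=a^2\kappa_n\int_{\tau_{n+1}}^{t_n}(\lambda/N)^3dt .$$
The last integral equals $N^{-3\gamma+O(\varepsilon)}$, because $Q$ stays within $\varepsilon$ of its maximum for a time $\gtrsim1/A_n$. So $\zeta$ has the stated size.

Finally, at time $t_n$,
$$\|P^{\rm o}\|_\lambda\preceq a\lambda^{1/2}/N\preceq N^{-23\gamma}\lambda^{-1/2}.$$
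Together with (7.3), this proves (7.6). ∎

### 7.3. The mean flow tilts the next wave

Let $n>n_0$. On $[t_n,\tau_n]$ put
$$\eta=\frac{y_{n-1}}{x_n}=N^{-\gamma+O(\varepsilon)}\frac{\lambda_*}\lambda,\qquad\sigma_1(t)=-\frac{24}\pi\,\frac{\eta^2}{\lambda^2}\int X^{-5}Y\,\Omega_n\,dX\,dY,$$
and define
$$\kappa_{n-1}=N_{n-1}\int_{t_n}^{\tau_n}\sigma_1\,dt . \tag{7.10}$$
Set $\kappa_J=\kappa$. These numbers are defined for every seed and depend continuously on it. Whenever $\kappa_i>0$, define $e_i$ by $\kappa_i=N_i^{-5\gamma+e_i}$.

**Lemma 12.** Assume the hypotheses of Lemma 11(b). On $[t_n,\bar t]$, the contribution of packet $n$ to $U_{n-1}$ is $\preceq N^{-1-2.98\gamma}$. Its first component is
$$\sigma_0(t)X+\sigma_1(t)XY^2+\widetilde O(N^{-1-6.9\gamma})$$
for some function $\sigma_0$. If $\bar t=\tau_n$, then $\kappa_{n-1}>0$ and
$$e_{n-1}=2e_n+O(\varepsilon). \tag{7.11}$$

*Proof.* **Persistence of the mean.** The time-independent function $\zeta H_{YY}$ solves (7.2) on $[t_n,\bar t]$ with error $\preceq N^{-0.3}$ in $L^1_tL^\infty$. By (7.3), (7.4) and (7.6),
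$$\|\Omega-\zeta H_{YY}\|_\lambda\preceq\zeta N^{-\gamma/2}\cdot\begin{cases}\lambda^{-1/2}&\text{before the trough},\\ \lambda^{1/2}/\lambda_*&\text{after the trough}.\end{cases} \tag{7.12}$$

**Moments.** Let $\phi$ range over a bounded subset of $C_c^2(\frac14,4)$. Set $Z_\phi=\int\phi(X)Y\,\Omega$.

At a fixed time with $\lambda\ge1$, let $w$ be $\phi(X)Y$ cut off smoothly at $Y\sim10\lambda$. Integration by parts gives
$$\int\Omega\,U[\Omega]\cdot\nabla w=\int w_{XY}(\lambda\Psi_Y^2-\lambda^{-1}\Psi_X^2)+(\lambda^{-1}w_{XX}-\lambda w_{YY})\Psi_X\Psi_Y .$$
Call this quadratic form $\mathcal I(\Omega)$. It is bounded with respect to $\|\cdot\|_\lambda$, and
$$\dot Z_\phi=\mathcal I(\Omega)+O(\|U_n\|_{L^\infty(\mathcal K)}).$$

At time $t_n'$ we have $Z_\phi\preceq N^{-1.2}$. On $[t_n',t_n]$, (7.3) gives $\mathcal I(\Omega)\preceq N^{-0.6}$. Hence $Z_\phi(t_n)\preceq N^{-0.6}$.

The stream function of $\zeta H_{YY}$ is $-\zeta H/\lambda$, up to an error of energy norm $O(\zeta\lambda^{-5/2})$. Thus
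$$\mathcal I(\zeta H_{YY})=\zeta^2\lambda^{-1}\int\phi'H_Y^2+O(\zeta^2\lambda^{-2}).$$
Using (7.12) and integrating in time, we obtain
$$Z_\phi(t)=\zeta^2\Big(\int\phi'H_Y^2\Big)\int_{t_n}^t\frac{dt'}\lambda+\widetilde O\Big(\zeta^2N^{-\gamma/2}\frac{\lambda(t)}{\lambda_*^2}\Big). \tag{7.13}$$
In particular, $Z_\phi\preceq\zeta^2\lambda/\lambda_*^2$.

**The field at the next packet.** Let $z'=(x_nX',y_nY')$ and $z=(x_{n-1}X,y_{n-1}Y)$. By (7.1), both $y'/x'$ and $x/x'$ are $\preceq N^{-0.33}$. Evenness of the far-field kernel gives
$$G=\frac4\pi\frac{xyx'y'}{(x'^2+y^2)^2}\big(1+\widetilde O(N^{-0.66})\big),$$
with the same bound for logarithmic derivatives of the error.

Up to $\widetilde O(N^{-1.2})$, the contribution to $U_{n-1}$ is therefore the velocity whose stream function is
$$\frac4{\pi\lambda^2}\,XY\int\frac{X'Y'\,\Omega(X',Y')}{(X'^2+\eta^2Y^2)^2}\,dX'dY' .$$
This integral is a moment $Z_\phi$. So the velocity is
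$$\preceq\zeta^2\lambda_*^{-3}=N^{-1-3\gamma+2e_n+O(\varepsilon)}.$$
Moreover,
$$\partial_Y\frac Y{(X'^2+\eta^2Y^2)^2}=X'^{-4}-6\eta^2Y^2X'^{-6}+O(\eta^4),\qquad\eta\preceq N^{-\gamma}.$$
Applying the moment bound to the remainder gives the stated expansion.

Finally, take $\phi=X^{-5}$ on $[\frac12,3]$. Then $\int\phi'H_Y^2<0$, so the main term of (7.13) contributes positively to (7.10). The largest contribution comes from times near the trough. Its size is
$$N^{1+O(\varepsilon)}\,\zeta^2\lambda_*^{-3}N^{-2\gamma}=N^{-5\gamma+2e_n+O(\varepsilon)}.$$
The contribution of the error in (7.13) is smaller by a factor $\widetilde O(N^{-\gamma/2})$. This proves (7.11). ∎

## 8. Completion of the proof of Proposition 4

**Closing the bootstrap.** Suppose that $|e_i|\le\gamma/100$ for $n\le i\le J$. We claim that every $(B_i)$ holds up to time $\min(\tau_i,\tau_n)$, and that (7.5) holds for every $i\ge n$. We regard $(B_i)$ as vacuous before $T_i$.

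Let $\bar t\le\tau_n$ be maximal such that every $(B_i)$ holds up to $\min(\bar t,\tau_i)$. Consider $U_i$ until that time.

- A neighbour $l<i$ has not yet reached $t_l'$. By Lemmas 10 and 11(a), it contributes $\preceq N_i^{-1.2}$.
- Packet $i+1$ satisfies the same bound before $t_{i+1}'$, for the same reason.
- On $[t_{i+1}',t_{i+1}]$ it satisfies that bound because $\lambda_{i+1}^{-2}\preceq N_i^{-1.2}$.

So $U_i$ is $\widetilde O(N_i^{-1.2})$, apart from the field of packet $i+1$ during $[t_{i+1},\tau_{i+1}]$.

For $i=J$ this exceptional field is absent, and (7.5) follows from the choice of seed. Now argue by descending induction on $i$. If $\bar t>t_{i+1}$, then $i+1\ge n$, and Lemma 12 applies to packet $i+1$. It bounds the exceptional field by $\widetilde O(N_i^{-1-2.98\gamma})$. When $i\ge n$, it also gives (7.5) for packet $i$ up to time $\bar t$.

For small $\varepsilon$, every $(B_i)$ is thus strictly improved. The integrals in $(B_i)$ are continuous in time, so $\bar t=\tau_n$. This proves the claim. In particular, (7.11) holds if $n>n_0$.

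**Choosing the seeds.** Take $\varepsilon$ so small that the error in (7.11) is less than $\gamma/200$. Suppose that on some closed interval of seeds we have $|e_i|\le\gamma/100$ for all $i\ge n$, and that $e_n$ attains both values $\pm\gamma/100$.

By (7.11) and continuity, the range of $e_{n-1}$ contains $[-\gamma/100,\gamma/100]$. So a closed subinterval has the same property for $n-1$. Starting from $n=J$, we reach $n=n_0$.

**The observable.** Now take $n=n_0$ and $t_*=t_{n_0}$, and write $L=L_{n_0}$ and $N=N_{n_0}$. Let $\chi_*$ be $xy^3$ times a cutoff supported in $\mathcal P_{n_0}(t_*)$ and equal to $1$ within $\xi$-distance $L^{1/2}$ of its centre. This function does not depend on $J$, and $\|\nabla\chi_*\|_2\le1$. Its support meets no other packet and no shell.

We have $\int XY^3H_{YY}=6\int XYH>0$. By (7.3) and (7.6), the truncated solution satisfies
$$\int\chi_*\,\omega(t_*)=x_n^2y_n^4\int XY^3\,\Omega=e^{-6ML}N^{-1-6\gamma+e_{n_0}+O(\varepsilon)} . \tag{8.1}$$

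**Removing the deletions.** Compare the truncated solution with the true Euler solution $\omega^\kappa$ having the same datum. Index $i>n_0+k$ is deleted at time $\tau_{i-k}$. By (3.1), this changes the velocity by at most $e^{-L_i/2}$ in $L^2$, since its shell and packet are supported at levels $s\ge L_i$.

Between deletions, apply (3.10) with $b=0$ and use (5.5). The two velocities differ in $L^2$ by at most
$$\sum_{i>n_0+k}\exp\Big(-\frac{L_i}2+\frac{C_0}\varepsilon L_{i-k}\Big).$$
Choose $k$ with $(1+\varepsilon)^k\ge4C_0/\varepsilon+40M$. Then the sum is at most $e^{-8ML}$. So (8.1) holds for $\omega^\kappa$ as well.

The quantity $\int\chi_*\omega^\kappa(t_*)$ is continuous in $\kappa$, and $e_{n_0}$ attains both values $\pm\gamma/100$. It therefore takes every value in
$$I=e^{-6ML}N^{-1-6\gamma}\,\big[N^{-\gamma/200},\,N^{\gamma/200}\big].$$
This interval has length at least $e^{-7ML}$. This proves Proposition 4, and with it Theorems 1 and 3 and Corollary 2. ∎
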